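\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathcal M}\newcommand{\Sk}{\mathcal S}
\newcommand{\g}{\mathfrak g}\newcommand{\n}{\mathfrak n}
\newcommand{\su}{\mathrm{SU}(2)}\newcommand{\osp}{\mathfrak{osp}(4|2)}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title{Finite type invariants count representations of knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

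The aim of this paper is to show that the rational finite type invariants of a knot count the nondegenerate $\su$ representations of its group, and that they count them \emph{without signs}. It follows that they distinguish a nontrivial knot from the unknot as soon as its representations are generically nondegenerate. We are not able to remove this last hypothesis, so the unknot problem in general is not settled here.

Finite type invariants were introduced for knots by Vassiliev \cite{V}, for homology spheres by Ohtsuki \cite{O}, and for arbitrary compact $3$-manifolds by Cochran and Melvin \cite{CM}, who asked whether they tell apart the manifolds in a given $H_1$-bordism class. A crossing change is one of their admissible surgeries, so all knot exteriors lie in one class. The first case of the question is then an older one: can a nontrivial knot have the finite type invariants of the unknot? The known partial answers concern classes of knots for which some particular polynomial, such as that of Alexander or Jones, can be shown to be nontrivial. A full answer would follow from the volume conjecture \cite{MM}, or from the AJ conjecture \cite{Ga} together with \cite{DG}.

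Gauge theory suggests another route. The group of a nontrivial knot has irreducible $\su$ representations \cite{KM}, and by Witten's prediction \cite{W1} each of them contributes an oscillating term to the asymptotics of the colored Jones polynomial. But these terms carry signs, and two representations with the same boundary values and the same Chern--Simons invariant might cancel. Three observations let us get around this.

\smallskip
1) ({\sl analyticity}) A quantum invariant is determined by finite type invariants, and hence so are its asymptotics at roots of unity. This is the point of view of \cite[\S4]{CM}.

\smallskip
2) ({\sl positivity}) In a stationary phase expansion, the amplitude $a_\rho$ at a nondegenerate critical point of $f$ involves a square root of $\det f''(\rho)$. However $a_\rho^2\det f''(\rho)$ is the same for all critical points. One should therefore look for an invariant that computes $\sum a_\rho a_{\rho'}\mathcal K(\rho,\rho')$, where the kernel $\mathcal K$ vanishes off the diagonal and equals $\det f''$ on it.

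\smallskip
3) ({\sl supersymmetry}) The Reidemeister torsion of $\rho\otimes\rho'$ is such a kernel, and the Lie superalgebra $\osp$ supplies it. Its even part contains two copies of $\mathfrak{sl}_2$ at the \emph{same} level, and its odd part consists of copies of $\C^2\otimes\C^2$.

\smallskip
We now give precise statements. Let $K\subset S^3$ be an oriented knot with exterior $E$, group $\pi$, meridian $\mu$ and longitude $\lambda$. Put $P=\mathrm{diag}(i,-i)$. Representations $\rho:\pi\to\su$ are taken up to conjugacy, and $\rho$ \emph{lies over} the point $(x,l)\in(0,1)\times\R/2\pi\Z$ if it can be conjugated so that
$$\rho(\mu)=e^{\pi xP},\qquad \rho(\lambda)=e^{lP}.$$
Every irreducible representation lies over a unique point. The noncentral abelian ones lie over $l=0$.

\begin{definition}
A representation $\rho$ is \emph{regular} if it is irreducible, $H^1(E;\Ad\rho)$ has dimension one, and $dx$ and $dl$ are both nonzero on this space. A point $b=(x,l)$ is \emph{regular for $K$} if every representation over $b$ is regular (there may be none). In that case $N_K(b)$ denotes the number of representations over $b$.
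\end{definition}

Near a regular representation, the representations form an analytic arc with coordinate $x$ \cite{HK}. By compactness $N_K(b)$ is finite, the regular points form an open set, and the representations over a neighborhood of a regular point $b$ consist of $N_K(b)$ such arcs.

\begin{theorem}\label{main}{\rm(counting theorem)}
Let $K$ and $K'$ be knots with the same rational finite type invariants. If $b$ is regular for both, then $N_K(b)=N_{K'}(b)$.
\end{theorem}

\begin{corollary}\label{detect}{\rm(detection)}
A knot $K$ is distinguished from the unknot by a rational finite type invariant in each of the following cases.
\begin{enumerate}
\item[\rm a)] Some point $b$ is regular for $K$ and has $N_K(b)>0$.
\item[\rm b)] $K$ is nontrivial, and $dx$ is injective on $H^1(E;\Ad\rho)$ for all but finitely many irreducible $\rho$.
\item[\rm c)] $K$ is nontrivial, $E$ contains no closed essential surface, and the $\mathrm{SL}_2(\C)$ character scheme of $\pi$ is generically reduced.
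\end{enumerate}
\end{corollary}

Nothing is assumed about the Alexander polynomial, about the signed count of representations, or about their Chern--Simons invariants.

In section 2 we express the $\osp$ invariants of $K$ through $\mathfrak{sl}_2$ invariants of $K$ together with finitely many auxiliary links. Section 3 contains two lemmas on torsion. In section 4 we state an asymptotic formula and deduce the results above. The formula is proved in section 5. In section 6 we indicate the limits of the method and its relation to earlier work.

\section{Finite type invariants from $\osp$}

Let $V_n$ be the $n$-dimensional simple $U_q(\mathfrak{sl}_2)$-module and $[n]$ its quantum dimension. For a framed link $\alpha\subset E$, let $J_n(\alpha)$ be the quantum invariant of $K\cup\alpha$, where $K$ is $0$-framed and colored by $V_n$, and $\alpha$ is colored by $V_2$. Let $\alpha(\rho)$ be the product of the traces of $\rho$ on the components of $\alpha$. Write $\mathcal O$ for the ring of rational functions of $q^{1/4}$ that are regular at $q^{1/4}=1$.

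Grade $\g=\osp$ by the Cartan generator of its subalgebra $\mathfrak{sp}_2$. Then
$$\g_0=\mathfrak{sl}_2\oplus\mathfrak{sl}_2\oplus\C,\qquad \g_{\pm1}=\C^2\otimes\C^2\ \ (\text{odd}),\qquad \g_{\pm2}=\C\ \ (\text{even}).$$
The invariant form restricts to the same form on both copies of $\mathfrak{sl}_2$, so they appear in $U_q(\g)$ with the same $q$. Put $\n=\g_{-1}\oplus\g_{-2}$.

Place $X=V_m\boxtimes V_n$ in weight $2$. Let $M$ be the $U_q(\g)$-module induced from $X$, with $\g_1\oplus\g_2$ acting by zero on $X$, and let $L$ be its simple quotient. By Kac's criterion \cite{Kac} and its quantum version \cite{Ge}, $L$ is finite dimensional for all $m,n$. Its weights therefore lie in $[-2,2]$.

Cut $K$ open, give it the zero framing, and color it by $L$. The resulting endomorphism of $L$ is a scalar $\Theta_{m,n}(K)$. The $R$-matrix is the identity at $q=1$, so by the argument of \cite{BL} the Taylor coefficients of $\Theta_{m,n}$ at $q=1$ are rational finite type invariants.

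Present $K$ as the closure of a $k$-braid. Let $F$ be the Fox Jacobian of its Artin automorphism, with the first row and column deleted. For a linear representation $\sigma$ of $\pi$ put
$$D(\sigma)=\det\bigl(1-\sigma(F)\bigr).$$

\begin{proposition}\label{insert}{\rm(insertion formula)}
There are finitely many framed links $\alpha_s,\alpha'_s\subset E$ and coefficients $c_s\in\mathcal O$ such that, for all $m,n$,
$$[m][n]\,\Theta_{m,n}(K)=\sum_s c_s\,J_m(\alpha_s)\,J_n(\alpha'_s).$$
Moreover, if $\tr\rho(\mu)\ne\tr\rho'(\mu)$, then
$$\sum_s c_s(1)\,\alpha_s(\rho)\,\alpha'_s(\rho')=D(\rho\otimes\rho').$$
\end{proposition}

\begin{proof}
{\sl Crossings.} The quantized enveloping algebra $B=\bigoplus_{d\ge0}B_d$ of $\n$ is a graded Hopf algebra in the ribbon category of weight supermodules over $U_q(\g_0)$, and $U_q(\g)$ is its double bosonization \cite{Ma}. Thus $M$ is a Yetter--Drinfeld module over $B$, and the $R$-matrix acts by the Yetter--Drinfeld braiding $u\otimes u'\mapsto u_{(-1)}u'\otimes u_{(0)}$. By the PBW theorem \cite{Yn}, $B$ has a form over $\mathcal O$ that reduces at $q=1$ to $U(\n)$.

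As a module $M=B\otimes X$ is free. Its coaction is
$$a\otimes\xi\longmapsto a_{(1)}S(a_{(3)})\otimes a_{(2)}\otimes\xi,$$
where the factor $a_{(3)}$ makes one full turn around $\xi$. So in each degree the braiding, and likewise its inverse, is a finite sum of ribbon graphs of the following kind. The two strands colored by $X$ cross once and carry no coupons. All other strands are colored by the $B_d$, and the coupons are structure maps of $B$. These graphs do not depend on $m$ and $n$.

{\sl Closing up.} Apply the braid to $X\otimes M^{\otimes(k-1)}$, where $X=B_0\otimes X$. Project the first factor back to $X$, and take the quantum supertrace over the part of the other factors that has total degree $d$.

We claim that the result is unchanged if $M$ is replaced by $L$. Choose a weight basis of $M$ adapted to the kernel $M'$ of $M\to L$. Consider a basis tensor whose factors lie in $M'$ exactly at a set $I\subset\{2,\dots,k\}$ of positions. Its image lies in $M'$ at the positions $p(I)$, where $p$ is the permutation of the braid. It can contribute to the trace only if $p(I)\subset I$. Since $p$ is a $k$-cycle, this forces $I=\emptyset$, which proves the claim.

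Thus $\Theta_{m,n}$ is the sum of these traces over $d\le4(k-1)$, times a framing factor. The pivotal element, the framing factor and the braiding of $U_q(\g_0)$ differ from those coming from $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ only by the usual super signs and by powers of $q^{1/4}$ that depend on the degrees alone. Now close the first strand too, which contributes $[m][n]$. We obtain a finite sum of $(\mathfrak{sl}_2\oplus\mathfrak{sl}_2)$-invariants of $K$, colored by $X$, together with ribbon graphs in $E$. Jones--Wenzl idempotents are defined over $\mathcal O$, so these graphs expand over $\mathcal O$ into pairs of links. This is the first assertion.

{\sl The classical limit.} At $q=1$ a ribbon graph in $E$ is evaluated on $(\rho,\rho')$ by contracting holonomies. If the overcrossing strand has meridian holonomy $\gamma$, a crossing becomes the map
$$a\otimes a'\longmapsto a_{(1)}\,\gamma(Sa_{(3)})\,\gamma(a')\otimes a_{(2)}$$
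of $U(\n)^{\otimes2}$. This is a coalgebra map. On primitive elements it is
\begin{equation}\label{quandle}
(z,z')\longmapsto\bigl((1-\gamma)z+\gamma z',\ z\bigr).
\end{equation}
The braid, preceded by the unit and followed by the counit in the first factor, is then a coalgebra endomorphism of $U(\n)^{\otimes(k-1)}$. On the graded space associated to the PBW filtration it is the supersymmetric algebra of its primitive part $F_1\oplus F_2$, where $F_j$ acts on $\g_{-j}^{k-1}$. The generating function of its supertraces is therefore
$$\det(1-tF_1)\big/\det(1-t^2F_2).$$
On $\g_{-2}$ the holonomies are trivial. So $F_2$ is the matrix of a $k$-cycle with one row and column deleted, and is nilpotent. The numerator has degree at most $4(k-1)$, and our sum equals $\det(1-F_1)$.

Finally, (\ref{quandle}) describes how the fixed point of an affine map moves under conjugation. The substitution $z_i\mapsto(1-\gamma_i)z_i$, where $\gamma_i$ is the holonomy of the $i$th meridian, passes from fixed points to cocycles, and so carries it to the Fox Jacobian. This substitution is invertible on $\rho\otimes\rho'$, because
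\begin{equation}\label{tensor}
\det(1-\gamma\otimes\gamma')=(\tr\gamma-\tr\gamma')^2\qquad(\gamma,\gamma'\in\su).
\end{equation}
Hence $\det(1-F_1)=D(\rho\otimes\rho')$.
\end{proof}

\section{Reidemeister torsion}

Call $b=(x_0,l_0)$ \emph{generic} for $K$ if it is regular, $l_0\notin\frac\pi2\Z$, and the arcs $\rho_1(x),\dots,\rho_N(x)$ through the representations over $b$ all lie over one curve $l=l(x)$. We allow $N=0$. Fix such a point and write $\rho_i=\rho_i(x_0)$.

With coefficients in $\Ad\rho_i$ we have $H^0(E)=0$, and $H^2(E)\cong H^2(\partial E)$ is identified with $\R$ by pairing with $P$. So the sign-refined torsion \cite{Tu} is a nonzero linear form $\tau$ on $H^1(E)$. We use the convention in which the torsion of a wedge of circles is the Haar volume on $H^1$. Define nonzero real numbers $f_i$ by
$$\tau=f_i\,dx\quad\text{at }\rho_i.$$

\begin{lemma}\label{diag}{\rm(diagonal lemma)}
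There is a constant $c\ne0$, whose modulus is universal, such that for all $i,j$
$$\lim_{x\to x_0}\frac{D(\rho_i\otimes\rho_j(x))}{(2\cos\pi x_0-2\cos\pi x)^2}=\delta_{ij}\,\frac{c\,l'(x_0)}{f_i}.$$
\end{lemma}

\begin{proof}
By (\ref{tensor}) the quotient is Wada's invariant $\mathcal K(\sigma)=D(\sigma)/\det(1-\sigma(\mu))$ for $\sigma=\rho_i\otimes\rho_j(x)$. Adjoining any $\gamma\in\pi$ as a generator gives another determinant $D_\gamma$ with $\mathcal K(\sigma)=D_\gamma(\sigma)/\det(1-\sigma(\gamma))$, up to a unit \cite{Wa}. So $\mathcal K$ is regular wherever some $1-\sigma(\gamma)$ is invertible. At such a point it vanishes unless $\sigma$ is acyclic.

Suppose $i\ne j$. Some $\gamma$ has different traces under $\rho_i$ and $\rho_j$, so $\mathcal K$ is regular at $\rho_i\otimes\rho_j$. This representation has invariant vectors on $\partial E$. Hence it is not acyclic on $\partial E$, and by duality it is not acyclic on $E$. Thus the limit is $0$.

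Suppose $i=j$. Twist $\sigma$ by the character $\mu\mapsto t$, and regard $\mathcal K$ as a meromorphic function of $(x,t)$ near $(x_0,1)$. Its denominator vanishes simply on the two curves $t=e^{\pm \sqrt{-1}\,\pi(x-x_0)}$ and nowhere else. Since $l'(x_0)\neq0$, taking $\gamma=\lambda$ shows that $\mathcal K$ is regular wherever $x\ne x_0$. So $\mathcal K$ is holomorphic, and the limit can be computed along $x=x_0$.

There $\rho_i\otimes\rho_i=1\oplus\Ad\rho_i$. The trivial summand contributes $\Delta(t)/(1-t)$, where $\Delta$ is the Alexander polynomial and $\Delta(1)=1$. By Yamaguchi's theorem \cite{Yg}, the Wada invariant of $t\cdot\Ad\rho$ for a regular $\rho$ has a simple zero at $t=1$. Its derivative there is a universal multiple of $dl/\tau$, up to a sign that depends only on the presentation of $\pi$. Since $dl/\tau=l'(x_0)/f_i$, the lemma follows.
\end{proof}

Next choose a Heegaard splitting $S^3=H_1\cup_\Sigma H_2$ of genus $g\ge3$ in which $K$ is the core of a handle of $H_2$, and put $d=3g-3$. Then $E=H_1\cup C$, where $C$ is a compression body with
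$$\pi_1C=\langle\mu,\lambda\rangle*\langle y_2,\dots,y_g\rangle.$$
We realize $\mu$ and $\lambda$ by simple closed curves on $\Sigma$, disjoint from the $g-1$ compressing disks of $C$.

Let $\M$ be the space of $\su$ representations of $\pi_1\Sigma$, and $(\M^*,\omega)$ the symplectic manifold of irreducible ones. Those that extend over $H_j$ form a connected Lagrangian $L_j\subset\M^*$. It carries a volume form $\nu_j$, induced by the Haar probability measure on $\su^g$.

Let $\Phi_x$ be Goldman's twist flow along $\lambda$. We parametrize it so that, on a representation of $\pi_1C$ with $\lambda\mapsto e^{lP}$ and $l$ near $l_0$, it multiplies the image of $\mu$ by $e^{\pi xP}$ and fixes those of $\lambda,y_2,\dots,y_g$. Then $L_1$ meets $\Phi_{x}L_2$ at $\rho_i(x)$. The intersection is transverse, since $dx\ne0$ on $H^1(E)$.

\begin{lemma}\label{split}{\rm(splitting lemma)}
Let $e,e'$ be bases of the tangent spaces of $L_1$ and $\Phi_{x_0}L_2$ at $\rho_i$. Then
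$$\frac{\nu_1(e)\;(\Phi_{x_0*}\nu_2)(e')}{\det\omega(e_a,e'_b)}=c'f_i,$$
where $c'\neq0$ is independent of $i$, and $|c'|$ depends only on $g$ and $b$.
\end{lemma}

\begin{proof}
The Mayer--Vietoris sequence reduces to $H^2(E)\cong H^2(C)$ and
$$0\to H^1(E)\to H^1(H_1)\oplus H^1(C)\to H^1(\Sigma)\to0 .$$
By multiplicativity, $\tau$ is the quotient of $\tau_{H_1}\wedge\tau_C$ by $\tau_\Sigma$. The sign in this formula depends only on dimensions and homology orientations, and so not on $i$.

The form $\tau_{H_1}$ is a constant multiple of $\nu_1$. The form $\tau_\Sigma$ is a constant multiple of $\omega^d$ \cite{W2}; the sign is constant because $\M^*$ is connected.

The space $C$ is homotopy equivalent to a wedge of $\partial E$ with $g-1$ circles. On $\partial E$ the summand $P^\perp$ of $\Ad\rho_i$ is acyclic, and it depends only on $b$. So $\tau_C$ is a nonzero function of $b$ times $dx\wedge dl\wedge dy$, where $dy$ is the Haar form in $y_2,\dots,y_g$ divided by the action of the diagonal torus. By Weyl's integration formula $\nu_2$ is a constant times $\sin^2l\;dl\wedge dy$, and $\Phi_x$ preserves $l$ and $y$. Hence $\tau_C$ is a function of $b$ times $dx\wedge\Phi_{x_0*}\nu_2$.

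It remains to note that $\omega^d(e,e')$ is a constant times $\det\omega(e_a,e'_b)$.
\end{proof}

\section{Counting representations}

From now on $q^{1/4}=e^{\pi i/2r}$, $h=1/r$, and $r\to\infty$ through the integers. Keep the generic point $b$. Let $\theta_0\in(0,\pi)$ satisfy $\cos\theta_0=\cos l_0$. Let $\chi$ be a smooth function, supported near $\theta_0$ and equal to $1$ in a smaller neighborhood of it. For $0<n<r$ put
$$g_n(x)=\frac2\pi\int_0^\pi e^{i\epsilon rx\theta}\chi(\theta)\sin n\theta\,d\theta .$$
Here $\epsilon=\pm1$ depends only on $l_0$ and is specified in section 5.

\begin{theorem}\label{amp}{\rm(amplitude theorem)}
If the support of $\chi$ is small enough, then for $x$ near $x_0$ and every framed link $\alpha\subset E$,
$$\sum_{0<n<r}g_n(x)J_n(\alpha)=r^{3/2}\Bigl(\sum_{i=1}^N z_{i,r}\,e^{irS_i(x)}a_i(x)\,\alpha(\rho_i(x))+o(1)\Bigr).$$
The functions $S_i$ are real, the functions $a_i$ are continuous, and:
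\begin{enumerate}
\item[\rm a)] $|z_{i,r}|=1$, and $z_{i,r}^2/z_{j,r}^2\to1$ for all $i,j$;
\item[\rm b)] $a_i(x_0)^2=c''f_i$, where $c''\ne0$ is independent of $i$, and $|c''|$ depends only on $g$ and $b$.
\end{enumerate}
The $z_{i,r}$, $S_i$ and $a_i$ do not depend on $\alpha$.
\end{theorem}

The proof occupies the next section. We first draw the consequences.

\begin{proof}[Proof that $\ref{amp}\Rightarrow\ref{main}$]
Consider
$$\Xi_r(K;x)=\sum_{0<m,n<r}g_m(x_0)\,g_n(x)\,[m][n]\,\Theta_{m,n}(K).$$
By Proposition \ref{insert}, each $[m][n]\Theta_{m,n}$ is a rational function of $q^{1/4}$, and for large $r$ none of them has a pole at $e^{\pi i/2r}$. A rational function is determined by its Taylor series. So $\Xi_r(K;x)$ depends only on the rational finite type invariants of $K$.

Fix $x\ne x_0$ near $x_0$. Proposition \ref{insert} and Theorem \ref{amp} give
$$r^{-3}\,\Xi_r=\sum_{i,j}z_{i,r}z_{j,r}\,e^{ir(S_i(x_0)+S_j(x))}a_i(x_0)a_j(x)\,D(\rho_i\otimes\rho_j(x))+o(1).$$
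Divide by $(2\cos\pi x_0-2\cos\pi x)^2$ and let $x$ approach $x_0$. By the diagonal lemma (\ref{diag}), the terms with $i\neq j$ tend to $0$, uniformly in $r$. In the terms with $i=j$, the factor that does not depend on $r$ tends to
$$c''f_i\cdot c\,l'(x_0)/f_i=c\,c''\,l'(x_0),$$
which is \emph{the same number for every $i$}. The factors $z_{i,r}^2$ are asymptotically equal. By Dirichlet's theorem there are arbitrarily large $r$ for which all the factors $e^{ir(S_i(x_0)+S_i(x))}$ are arbitrarily close to $1$. Therefore
\begin{equation}\label{count}
\lim_{x\to x_0}\ \limsup_{r\to\infty}\ \frac{|\Xi_r(K;x)|}{r^3\,(2\cos\pi x_0-2\cos\pi x)^2}=|c\,c''\,l'(x_0)|\;N_K(b).
\end{equation}
When $N_K(b)=0$ the right side is read as $0$.

Now let $b$ be any point that is regular for both $K$ and $K'$. Over a neighborhood of $b$, the representations of the two knots form finitely many analytic arcs. Their images are finitely many distinct germs of curves $l=l(x)$, each with $l'\ne0$. On a given germ choose a nearby point that lies on no other germ and has $l\notin\frac\pi2\Z$. This point is generic for both knots. Apply (\ref{count}) to both, with the same $\chi$ and with Heegaard splittings of the same genus. It shows that the two knots have the same number of arcs over the given germ. Summing over the germs gives $N_K(b)=N_{K'}(b)$.
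\end{proof}

\begin{proof}[Proof of $\ref{detect}$]
a) Abelian representations are not regular, so $b$ has $l\ne0$. Then $b$ is regular for the unknot, with no representation over it. Apply Theorem \ref{main}.

b) Apart from finitely many points, the irreducible representations form a one-dimensional semialgebraic manifold with local coordinate $x$. On it the function $l$ has only finitely many critical values. So for all but finitely many values of $l$, every point $(x,l)$ is regular. By Zentner's form \cite{Ze} of the theorem of Kronheimer and Mrowka, the image of the representations of a nontrivial knot in the cylinder $[0,1]\times\R/2\pi\Z$ contains a homologically essential closed curve. Thus every value of $l$ occurs, and a) applies.

c) For such a knot every component of the character variety is a curve on which $\tr\mu$ is nonconstant (\cite[\S2]{CCGLS} and \cite[2.0.3]{CGLS}). If the scheme is generically reduced, b) applies.
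\end{proof}

\section{The semiclassical limit}

This section proves Theorem \ref{amp}. We use the standard semiclassical calculus as in \cite{Du,GS,Zw}. We write $\equiv$ for equality up to an error of norm $O(h^j)$ for every $j$.

Let $\Sk$ be the Kauffman bracket skein algebra of $\Sigma$ over $\C[A^{\pm1}]$. The multicurves form a basis, and we attach a sign $-1$ to each of their components. Then $\Sk/(A+1)$ is the ring of functions on the $\mathrm{SL}_2(\C)$ character variety, and a curve corresponds to its trace \cite{PS}.

For $A=-e^{\pi ih/2}$, each $a\in\Sk$ acts by an operator $T_a$ on the Hilbert space $\mathcal H_r$ of \cite{BHMV}. Multicurves act by Hermitian operators, and simple closed curves have spectrum in $[-2,2]$. For each mapping class $\varphi$ fix a unitary lift $R_\varphi$, so that $R_\varphi T_aR_\varphi^{-1}=T_{\varphi a}$.

A \emph{cutoff} is a product $\prod\phi_i(T_{a_i})$, where the $\phi_i$ are smooth functions and the $a_i$ are real linear combinations of multicurves. Its \emph{support} is the set of $y\in\M$ with $a_i(y)\in\operatorname{supp}\phi_i$ for all $i$. Traces separate the points of $\M$, so there are cutoffs $\phi(T_a)$ with $\phi(a)=1$ near a given point and with arbitrarily small support.

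\begin{lemma}\label{loc}{\rm(localization lemma)}
If a cutoff $Q$ has empty support, then $Q\equiv0$.
\end{lemma}

\begin{proof}
Call a sequence of operators \emph{tame} if its $j$-fold commutators with operators $T_a$ are $O(h^j)$ for all $j\ge0$. The tame sequences form an algebra. It contains the $T_a$, because commutators in $\Sk$ are divisible by $A+1$. By Duhamel's formula the $j$-fold commutators of $e^{itT_a}$ are $O(h^j(1+|t|)^j)$. By Fourier inversion, all cutoffs are tame.

Suppose $\phi$ and $\psi$ have disjoint supports, which we may take to be compact. Then $\phi(s)\psi(t)=(s-t)^j\kappa(s,t)$ with $\kappa$ smooth and compactly supported. Expanding $\kappa$ as a Fourier integral bounds $\phi(T_a)B\psi(T_a)$ by a multiple of $\|\mathrm{ad}_{T_a}^jB\|$. So $\phi(T_a)B\psi(T_a)\equiv0$ for tame $B$.

Choose $\tilde\phi_i$ equal to $1$ near the support of $\phi_i$, so that $\tilde Q=\prod\tilde\phi_i(T_{a_i})$ still has empty support. By the last paragraph $\tilde QQ\equiv Q$, and it suffices to show that $\|\tilde Q\|\to0$. Modulo sequences that tend to zero, the $T_a$ generate a commutative $C^*$-algebra. We need only check that each of its characters is a point of $\M$.

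Such a character is a real $\mathrm{SL}_2(\C)$ character with traces in $[-2,2]$ on all simple closed curves. If it is reducible, or has image the quaternion group $Q_8$, it is unitary. Otherwise it is irreducible on some one-holed torus, by the theorem of \cite{DLS} recalled below. There its three generating traces lie in $[-2,2]$ and the boundary trace is less than $2$, so the restriction is an irreducible $\su$ character. A real character comes from $\su$ or from $\mathrm{SL}_2(\R)$ \cite[III.1.1]{MS}, and the second case is now excluded.
\end{proof}

Fix a pants decomposition of $\Sigma$ of ``sausage type'' \cite{DLS}. Its dual graph is planar and has a loop. Let $U\subset\M^*$ consist of the representations that are irreducible on every pair of pants. We need three known results.

\smallskip
(i) The angles of the pants curves, divided by $\pi$, are action variables. They identify $U$ with $\T\times\Delta\subset T^*\T$, where $\T$ is a $d$-torus and $\Delta$ is an open polytope \cite{JW}.

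\smallskip
(ii) Identify the basis vector of $\mathcal H_r$ with colors $c$ with the normalized exponential $e^{ic\cdot s}$, a section of a flat line bundle on $\T$. Then each multicurve acts by a band matrix. Over $\Delta$ this matrix is a classical semiclassical pseudodifferential operator, whose principal symbol is the trace function and whose subprincipal symbol vanishes \cite{D1}.

\smallskip
(iii) The union $\Omega$ of the sets $U_\varphi=\varphi^{-1}U$ contains every irreducible representation whose image is not $Q_8$ \cite{DLS}.

\smallskip
For $g\ge3$ the manifold $\M^*$ is simply connected \cite{DU}. By (iii), $\Omega$ omits at most finitely many points, so it is simply connected too. We regard $U_\varphi$, together with $R_\varphi$, as a chart. Let $\Psi$ be the algebra of classical pseudodifferential operators with compact microsupport in $U$.

\begin{lemma}\label{chart}{\rm(chart lemma)}
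If $Q$ is a cutoff and $B\in\Psi$, then $QB\in\Psi$, and its symbol is given by the usual functional calculus. A cutoff $\phi(T_a)$ whose support lies close enough to a point of $U$ belongs to $\Psi$.
\end{lemma}

\begin{proof}
Let $\psi$ be a function of the action variables, compactly supported in $\Delta$ and equal to $1$ near the microsupport of $B$. Then $\tilde T=\psi T_a\psi$ is a self-adjoint element of $\Psi$. The operator $e^{it\tilde T}B$ is pseudodifferential, has the same microsupport as $B$, and has seminorms that grow polynomially in $t$. So $(T_a-\tilde T)e^{it\tilde T}B\equiv0$, with constants polynomial in $t$. Duhamel's formula and Fourier inversion give $\phi(T_a)B\equiv\phi(\tilde T)B$. This proves the first statement.

For the second, take $\psi$ to be a product of functions of the individual pants curves, equal to $1$ near the support of $\phi(T_a)$. Then $\psi\in\Psi$, and $\phi(T_a)\equiv\phi(T_a)\psi$ by Lemma \ref{loc}.
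\end{proof}

A \emph{WKB function} on a Lagrangian $Y\subset T^*\T$ is given locally, after a unitary partial Fourier transform, by $e^{iS(s)/h}a(s,h)$. Here $Y$ is the graph of $dS$ and $a\sim\sum h^ja_j$. We shall use the \emph{square} of its usual symbol, namely the complex $d$-form
$$\sigma=i^{-e}\,a_0^2\,ds_1\wedge\dots\wedge ds_d\quad\text{on }Y,$$
where $e$ is the number of variables that were transformed. By stationary phase this is independent of the presentation. No Maslov index appears, because the square of $e^{\pi i\,\mathrm{sgn}(H)/4}|\det H|^{-1/2}$ is $i^k/\det H$ for a real symmetric $k\times k$ matrix $H$.

For the same reason, suppose that $Y$ and $Y'$ meet at a single point, transversely, with tangent bases $e$ and $e'$. Then for some real $\vartheta$,
\begin{equation}\label{pair}
\langle u,u'\rangle^2=(2\pi ih)^d\,e^{i\vartheta/h}\Bigl(\frac{\sigma(u)(e)\;\overline{\sigma(u')(e')}}{\det\omega(e_a,e'_b)}+O(h)\Bigr).
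\end{equation}
Also, $\|u\|^2$ tends to $\int|\sigma(u)|$. Finally, let an operator have real principal symbol $p$ vanishing on $Y$ and subprincipal symbol $p_1$. If it annihilates $u$, then
\begin{equation}\label{transport}
\mathcal L_{H_p}\sigma(u)+2ip_1\,\sigma(u)=0 .
\end{equation}

\begin{lemma}\label{uniq}{\rm(uniqueness lemma)}
Let $u$ be a polynomially bounded sequence of functions of $n$ variables, and let $y$ be a point of a Lagrangian $Y$. Suppose that, microlocally near $y$, $u$ is annihilated by $n$ classical operators whose principal symbols vanish on $Y$ and have independent differentials at $y$. Then near $y$ we have $u\equiv c_ru_0$, where the $c_r$ are scalars and $u_0$ is a WKB function on $Y$ with nonvanishing symbol.
\end{lemma}

\begin{proof}
After a partial Fourier transform and multiplication by $e^{-iS/h}$, we may assume that $Y$ is the zero section and $y$ is the origin. Multiply the system by a matrix parametrix to bring it to the form $hD_j+hB_j$. Modulo operators composed with the $hD_k$, and modulo $O(h)$, each $B_j$ is multiplication by a function. Substituting the equations into themselves repeatedly gives $D_ju\equiv b_j(s,h)\,u$ near $y$, with classical symbols $b_j$.

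The system is elliptic off $Y$. So after a cutoff in the momenta, these equations hold with all derivatives on a small ball. Integrating along rays gives
$$u(s)\equiv u(0)\exp\Bigl(i\int_0^1\sum_js_j\,b_j(ts,h)\,dt\Bigr).\qedhere$$
\end{proof}

We must keep track of the scalars $c_r$. Let $\A$ be the multiplicative group of complex sequences that are bounded and bounded away from zero, modulo the sequences $e^{ir\vartheta}(1+o(1))$ with $\vartheta$ real. Note that $\C^*$ embeds in $\A$, so signs are not lost. A sequence in $\mathcal H_r$ is a \emph{WKB state} near a point of $U$ if microlocally it equals $c_ru_0$, where $u_0$ is a WKB function and $c_r$ is bounded and bounded away from zero. Its symbol is $[c_r^2]\,\sigma(u_0)$, a form with coefficients in $\A$.

\begin{proposition}\label{glue}
The notion of a WKB state does not depend on the chart. After multiplying the symbols in each chart by a constant of modulus one in $\A$, they agree on all overlaps. Formula {\rm(\ref{pair})} then holds in $\A$ throughout $\Omega$.
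\end{proposition}

\begin{proof}
Suppose that $y$ and $\varphi y$ both lie in $U$, and consider the kernel of $R_\varphi$ on $\T\times\T$. It satisfies $T_{\varphi a}R_\varphi-R_\varphi T_a=0$ for every multicurve $a$. By (ii), these are equations with vanishing subprincipal symbols. Their principal symbols cut out the graph of $\varphi$ transversely. By Lemma \ref{uniq}, near $(\varphi y,y)$ the kernel is $c_r$ times a WKB function on this graph.

Now $R_\varphi\,\phi(T_a)=\phi(T_{\varphi a})R_\varphi$. With Lemma \ref{chart}, this shows that $R_\varphi$ sends a function microsupported near $y$ to one microsupported near $\varphi y$. On such functions $R_\varphi$ is therefore $c_r$ times an elliptic Fourier integral operator. By unitarity, $c_r$ is bounded and bounded away from zero.

By (\ref{transport}), the symbol of the kernel is invariant under the Hamiltonian flows of all traces. So it is a constant multiple of the Liouville form. Hence $R_\varphi$ carries WKB states to WKB states, and it pushes their symbols forward up to a locally constant factor in $\A$. By unitarity again, this factor has modulus one.

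The same applies to the transition $R_{\varphi'}R_\varphi^{-1}$ between any two charts. The resulting factors form a locally constant \v Cech cocycle on $\Omega$. As $\Omega$ is simply connected, it is a coboundary. Constants of modulus one cancel in (\ref{pair}).
\end{proof}

\begin{proposition}\label{handle}
The unit vector $v$ of a handlebody $H$ bounded by $\Sigma$ is a WKB state on its Lagrangian $L$, throughout $\Omega$. Its symbol is $k\nu$, where $\nu$ is the Haar form and $k\in\A$ is a constant of modulus one.
\end{proposition}

\begin{proof}
The vector $v$ is annihilated by the kernel of the surjection from $\Sk$ to the skein module of $H$. This surjection is defined over $\R[A^{\pm1}]$ and its target is free. So every real polynomial function vanishing on the character variety of $H$ lifts to an annihilator of $v$ with coefficients in $\R[A^{\pm1}]$. These functions cut out $L$ transversely in $\M^*$. By Lemma \ref{uniq} we have $v\equiv c_ru_0$ near each point of $L\cap\Omega$, and $v\equiv0$ near the other points of $\Omega$.

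Next we show that $\langle T_av,v\rangle\to\int a\,|\nu|$ for every $a\in\Sk$. Expand the image of $a$ in $H$ in the spin network basis. The coefficients are regular at $A=-1$, and the inner product is the coefficient of the empty network. At $A=-1$ the other networks are functions with Haar integral zero, so the limit is as stated. By polynomial approximation the same holds with cutoffs inserted. It follows that $|c_r|^2\,|\sigma(u_0)|\to|\nu|$. In particular $v$ is a WKB state.

Finally $A=-1-\frac{\pi i}2h+O(h^2)$. By (ii), an annihilator with coefficients in $\R[A^{\pm1}]$ has real principal symbol and purely imaginary subprincipal symbol. So the equations (\ref{transport}) are real. Their vector fields span $TL$, and therefore the argument of $\sigma(u_0)/\nu$ is locally constant. Thus $\sigma(v)/\nu$ is a locally constant element of $\A$ of modulus one. Since $L\cap\Omega$ is connected, it is constant.
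\end{proof}

\begin{proof}[Proof of Theorem $\ref{amp}$]
Let $w$ and $v$ be the unit vectors of $H_1$ and $H_2$. Write $T_\lambda=2\cos\theta$, with $\theta$ an operator with spectrum in $(0,\pi)$, and put $v_n=(\sin n\theta/\sin\theta)\,v$. This is the vector of $H_2$ containing $K$ colored by $V_n$. Push $\alpha$ into a collar of $\Sigma$. Then
$$J_n(\alpha)=\frac{\langle T_\alpha v_n,w\rangle}{\langle v,w\rangle},\qquad |\langle v,w\rangle|=\Bigl(\sqrt{2/r}\,\sin\frac\pi r\Bigr)^g .$$
The Fourier coefficients $g_n(x)$ decay rapidly as $n$ moves away from $rx$. So
$$u:=\sum_{0<n<r}g_n(x)\,v_n\equiv e^{i\epsilon x\theta/h}\,\frac{\chi(\theta)}{\sin\theta}\,v .$$
In the exponent we may replace $\theta$ by a smooth function of $T_\lambda$ that agrees with it near the support of $\chi$. The Hamiltonian flow of $\theta$ is the twist flow \cite{JW}. We choose $\epsilon$ so that $e^{i\epsilon x\theta/h}$ quantizes $\Phi_x$.

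{\sl Localization.} The vector $w$ is an eigenvector of each meridian of $H_1$, with eigenvalue $2\cos\pi h$. The same holds for $u$ and the compressing curves of $C$. Moreover $T_\mu v_n=2\cos(\pi n/r)\,v_n$. Hence $w$ and $u$ are fixed, up to $\equiv$, by suitable cutoffs in these curves and in $\lambda$.

The supports of these cutoffs meet in an arbitrarily small neighborhood of a compact set $Z$. This set consists of the representations of $\pi$ with $x$ in a small interval about $x_0$ and $\theta\in\operatorname{supp}\chi$. All of them are irreducible. One part $Z_+$ of $Z$ lies on the arcs $\rho_i(x)$. The other part $Z_-$ lies over points near $(x_0,-l_0)$.

The flow $\Phi$ preserves $\tr\lambda$, which is neither $0$ nor $\pm2$ on $Z$. It also preserves the images of $\lambda,y_2,\dots,y_g$, and these do not all commute. So the trajectories through $Z$ stay in $\Omega$.

Choose cutoffs $Q_1,Q_2,\dots$ of the form $\phi(T_a)$, with small supports. The first $N$ are centered at the $\rho_i$, have disjoint supports, and equal $1$ near the corresponding parts of $Z_+$. The others lie near $Z_-$, and each point of $Z_-$ has a neighborhood on which one of them equals $1$. Put $B_j=Q_j\prod_{j'<j}(1-Q_{j'})$. The remainder $1-\sum B_j$ has support disjoint from $Z$, so Lemma \ref{loc} gives
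$$\langle T_\alpha u,w\rangle\equiv\sum_j\Bigl\langle\frac{\chi(\theta)}{\sin\theta}\,v,\ e^{-i\epsilon x\theta/h}\,T_\alpha^*B_jw\Bigr\rangle .$$

{\sl Propagation.} By Lemma \ref{chart} and Proposition \ref{handle}, $T_\alpha^*B_jw$ is a WKB state on $L_1$ with small microsupport. Divide the time interval into steps so short that during each step this microsupport stays in one chart. During a step, Duhamel's formula lets us replace $\theta$ by an element of $\Psi$. That element has vanishing subprincipal symbol along the trajectory, by (ii). Its propagator therefore carries WKB states to WKB states and transports their symbols by the flow. By Proposition \ref{glue} we may change charts between steps.

For $j>N$, the resulting state is microsupported where the holonomy of $\mu$ is close to $e^{\pm2\pi x_0P}\ne1$. This is away from $L_2$, so these terms are negligible.

For $j=i\le N$, the resulting state lies on $\Phi_{-x}L_1$. Within its microsupport this Lagrangian meets $L_2$ only at $\Phi_{-x}\rho_i(x)$, and transversely. By stationary phase the $i$th term is
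$$c_{i,r}\,(2\pi h)^{d/2}\,e^{irS_i(x)}\bigl(b_i(x)\,\alpha(\rho_i(x))+O(h)\bigr).$$
Here $b_i$ is continuous, and $c_{i,r}$ is independent of $x$ and $\alpha$, since only the length of the last step varies with $x$.

{\sl The square of the amplitude.} Let $k_1\nu_1$ and $k_2\nu_2$ be the symbols of $w$ and $v$. Apply (\ref{pair}) at $x=x_0$ with $\alpha$ empty. By the splitting lemma (\ref{split}),
$$[c_{i,r}^2]\;b_i(x_0)^2=\pm\,i^d\,k_2\bar k_1\,\frac{c'f_i}{\sin^2\theta_0}\qquad\text{in }\A,$$
where the sign is independent of $i$.

By the definition of $\A$, we may add a constant to $S_i$ and rescale $b_i$ so that two things hold. First, each $c_{i,r}^2$ is asymptotic to one and the same sequence of modulus one. Second, $b_i(x_0)^2=c'f_i/\sin^2\theta_0$. Finally $(2\pi h)^{d/2}/|\langle v,w\rangle|$ is asymptotic to $r^{3/2}$ times a positive constant depending only on $g$. Dividing by $\langle v,w\rangle$ gives the theorem.
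\end{proof}

\section{Limitations and relationships with other work}

Regularity is used twice. It makes the stationary points nondegenerate, and it makes the torsion kernel nonzero on the diagonal. When representations come in larger families, for instance when they can be bent along an essential torus, the limit in Lemma \ref{diag} may vanish on the diagonal as well. Formula (\ref{count}) then gives no information. What we have shown is that a nontrivial knot with the finite type invariants of the unknot must be degenerate everywhere: over each point in the image of its representations there must be one that is not regular.

We have also not treated closed manifolds. An analogue of Theorem \ref{main} for Ohtsuki's invariants would need a version of $\Theta_{m,n}$ for homology spheres that is determined by finite type invariants and can be evaluated at roots of unity.

Several ingredients are adapted from earlier work. That the odd part of a supergroup inserts a torsion into Chern--Simons theory is known in physics \cite{RS,MW}. The appearance of Burau matrices in the limit of an $R$-matrix goes back to Rozansky \cite{Ro}, and the crossing formula in section 2 is of the kind used by Garoufalidis and Kashaev \cite{GK}. Asymptotics like those of Theorem \ref{amp} were obtained for the figure eight knot by Charles and March\'e \cite{ChM}. The plan of approaching Witten's asymptotics through curve operators and compatible pants decompositions is due to March\'e and Paul and to Detcherry \cite{MP,D1,D2,DLS}. The step that appears to be new is the use of two copies of $\mathfrak{sl}_2$ at equal levels, so that the sign of the torsion cancels the sign of the squared amplitude.

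\begin{thebibliography}{CCGLS}\small
\bibitem[BHMV]{BHMV} C.~Blanchet, N.~Habegger, G.~Masbaum, P.~Vogel, Topological quantum field theories derived from the Kauffman bracket, Topology 34 (1995).
\bibitem[BL]{BL} J.~Birman, X.-S.~Lin, Knot polynomials and Vassiliev's invariants, Invent. Math. 111 (1993).
\bibitem[CCGLS]{CCGLS} D.~Cooper, M.~Culler, H.~Gillet, D.~Long, P.~Shalen, Plane curves associated to character varieties of 3-manifolds, Invent. Math. 118 (1994).
\bibitem[CGLS]{CGLS} M.~Culler, C.~Gordon, J.~Luecke, P.~Shalen, Dehn surgery on knots, Ann. of Math. 125 (1987).
\bibitem[ChM]{ChM} L.~Charles, J.~March\'e, Knot state asymptotics I, II, Publ. Math. IH\'ES 121 (2015).
\bibitem[CM]{CM} T.~Cochran, P.~Melvin, Finite type invariants of 3-manifolds, Invent. Math. 140 (2000).
\bibitem[D1]{D1} R.~Detcherry, Asymptotic formulae for curve operators in TQFT, Geom. Topol. 20 (2016).
\bibitem[D2]{D2} R.~Detcherry, Geometric quantization and semi-classical limits of pairings of TQFT vectors, arXiv:1412.4333.
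\bibitem[DG]{DG} N.~Dunfield, S.~Garoufalidis, Non-triviality of the A-polynomial for knots in $S^3$, Algebr. Geom. Topol. 4 (2004).
\bibitem[DLS]{DLS} R.~Detcherry, T.~Le Fils, R.~Santharoubane, Compatible pants decompositions for $\mathrm{SL}_2(\C)$ representations of surface groups, arXiv:2210.09854.
\bibitem[DU]{DU} G.~Daskalopoulos, K.~Uhlenbeck, An application of transversality to the topology of the moduli space of stable bundles, Topology 34 (1995).
\bibitem[Du]{Du} J.~Duistermaat, Oscillatory integrals, Lagrange immersions and unfolding of singularities, Comm. Pure Appl. Math. 27 (1974).
\bibitem[Ga]{Ga} S.~Garoufalidis, On the characteristic and deformation varieties of a knot, Geom. Topol. Monogr. 7 (2004).
\bibitem[Ge]{Ge} N.~Geer, Some remarks on quantized Lie superalgebras of classical type, J. Algebra 314 (2007).
\bibitem[GK]{GK} S.~Garoufalidis, R.~Kashaev, Multivariable knot polynomials from braided Hopf algebras with automorphisms, arXiv:2311.11528.
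\bibitem[GS]{GS} V.~Guillemin, S.~Sternberg, Semi-classical analysis, International Press, 2013.
\bibitem[HK]{HK} M.~Heusener, E.~Klassen, Deformations of dihedral representations, Proc. Amer. Math. Soc. 125 (1997).
\bibitem[JW]{JW} L.~Jeffrey, J.~Weitsman, Toric structures on the moduli space of flat connections on a Riemann surface, Adv. Math. 106 (1994).
\bibitem[Kac]{Kac} V.~Kac, Representations of classical Lie superalgebras, Lecture Notes in Math. 676 (1978).
\bibitem[KM]{KM} P.~Kronheimer, T.~Mrowka, Dehn surgery, the fundamental group and SU(2), Math. Res. Lett. 11 (2004).
\bibitem[Ma]{Ma} S.~Majid, Double-bosonization of braided groups and the construction of $U_q(\g)$, Math. Proc. Cambridge Philos. Soc. 125 (1999).
\bibitem[MM]{MM} H.~Murakami, J.~Murakami, The colored Jones polynomials and the simplicial volume of a knot, Acta Math. 186 (2001).
\bibitem[MP]{MP} J.~March\'e, T.~Paul, Toeplitz operators in TQFT via skein theory, Trans. Amer. Math. Soc. 367 (2015).
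\bibitem[MS]{MS} J.~Morgan, P.~Shalen, Valuations, trees, and degenerations of hyperbolic structures I, Ann. of Math. 120 (1984).
\bibitem[MW]{MW} V.~Mikhaylov, E.~Witten, Branes and supergroups, Comm. Math. Phys. 340 (2015).
\bibitem[O]{O} T.~Ohtsuki, Finite type invariants of integral homology 3-spheres, J. Knot Theory Ramifications 5 (1996).
\bibitem[PS]{PS} J.~Przytycki, A.~Sikora, On skein algebras and $\mathrm{Sl}_2(\C)$-character varieties, Topology 39 (2000).
\bibitem[Ro]{Ro} L.~Rozansky, The universal $R$-matrix, Burau representation, and the Melvin--Morton expansion of the colored Jones polynomial, Adv. Math. 134 (1998).
\bibitem[RS]{RS} L.~Rozansky, H.~Saleur, Reidemeister torsion, the Alexander polynomial and $U(1,1)$ Chern--Simons theory, J. Geom. Phys. 13 (1994).
\bibitem[Tu]{Tu} V.~Turaev, Reidemeister torsion in knot theory, Russian Math. Surveys 41 (1986).
\bibitem[V]{V} V.~Vassiliev, Cohomology of knot spaces, Adv. Soviet Math. 1 (1990).
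\bibitem[W1]{W1} E.~Witten, Quantum field theory and the Jones polynomial, Comm. Math. Phys. 121 (1989).
\bibitem[W2]{W2} E.~Witten, On quantum gauge theories in two dimensions, Comm. Math. Phys. 141 (1991).
\bibitem[Wa]{Wa} M.~Wada, Twisted Alexander polynomial for finitely presentable groups, Topology 33 (1994).
\bibitem[Yg]{Yg} Y.~Yamaguchi, A relationship between the non-acyclic Reidemeister torsion and a zero of the acyclic Reidemeister torsion, Ann. Inst. Fourier 58 (2008).
\bibitem[Yn]{Yn} H.~Yamane, Quantized enveloping algebras associated with simple Lie superalgebras and their universal $R$-matrices, Publ. RIMS 30 (1994).
\bibitem[Ze]{Ze} R.~Zentner, Integer homology 3-spheres admit irreducible representations in $\mathrm{SL}(2,\C)$, Duke Math. J. 167 (2018).
\bibitem[Zw]{Zw} M.~Zworski, Semiclassical analysis, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
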